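\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^N}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Regularization by jump noise for conservation laws]{Optimal regularization by jump noise for multidimensional scalar conservation laws}
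\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider scalar conservation laws in any dimension $N$, forced by additive L\'evy noise which is smooth in space. If the flux is non-degenerate and small jumps occur at a polynomial rate, we prove that bounded solutions immediately gain one full derivative in $L^1$, up to a single logarithm. The resulting range of Sobolev spaces, $W^{s,p}$ with $sp<1$, is optimal and depends neither on the dimension nor on the order of degeneracy of the flux. Without noise there is no uniform smoothing beyond $s=1/N$.
\end{abstract}

\subjclass[2020]{60H15, 60H50, 35L65, 35B65}
\keywords{stochastic conservation law, regularization by noise, L\'evy noise, kinetic formulation, Oleinik estimate}

\maketitle

\section{Introduction}

This paper is concerned with the smoothing effect for stochastic conservation laws
\begin{equation}\label{eq}
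\begin{split}
\dd u+\diver(B(u))\,\dd t&=\dd Z,\qquad x\in\T,\ t>0,\\
u(0)&=u_0,
\end{split}
\end{equation}
where $u_0\in L^\infty(\T)$, $B\in C^\infty(\R;\R^N)$ and $Z$ is a L\'evy process with values in a space of smooth functions on $\T$. We write $b=B'$.

For $N=1$ and a uniformly convex flux, Oleinik's inequality \cite{Ol} turns bounded data into $BV$ solutions. This fails in higher dimensions. An oscillation around a state $\xi$ hardly feels the nonlinearity if its wave vector is orthogonal to $b'(\xi)$, and for $N\ge2$ such \emph{resonant} directions always exist. Suppose that $k$ derivatives $b'(\xi),\dots,b^{(k)}(\xi)$ are needed to span $\R^N$, so that $k\ge N$. For the unforced equation, velocity averaging gives $W^{s,1}$ regularity for $s<\frac1{2k+1}$ \cite{LPT} and, under a further condition on $b'$, for $s<\frac1{k+2}$ \cite{TT}. Lions, Perthame and Tadmor conjectured that the optimal exponent is $\frac1k$. Resonant waves show that it cannot be larger \cite{Ju,CHJ}.

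Averaging lemmas were extended to stochastically forced equations in \cite{DV,GH,EKM}. There the noise is an error term, and the exponents are at most the deterministic ones. For instance, the estimate of Gess and Hofmanov\'a \cite{GH}, which is the starting point of this work, gives $s<\frac1{6k(k+2)}$ in the hyperbolic case. Regularizing effects of noise are known when the noise multiplies the flux or the Hamiltonian \cite{GS,CG,GG}, and the effect of a deterministic force on velocity averages was studied in \cite{BJ}. For L\'evy forcing, well-posedness and propagation of $BV$ regularity can be found in \cite{BKaM,BKoM}.

We show that a forcing with jumps removes the multidimensional obstruction altogether. The precise framework is given in Section \ref{sec:prelim}. Let
\[
\tau_R:=\inf\{t\ge0:\ \|u(t)-Z(t)\|_{L^\infty}+\|Z(t)\|>R\},\qquad \tau_*:=\sup_R\tau_R .
\]
Thus $[0,\tau_*)$ is the maximal interval on which $u$ is locally bounded. We have $\tau_*=\infty$ if $Z$ is constant in space, if $Z$ has finite variation, or if $b$ grows at most linearly.

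\begin{thm}\label{thm:main}
Assume that $b',\dots,b^{(k)}$ span $\R^N$ at every point, and that the jumps of $Z$ of size larger than $a$ have intensity at least of order $a^{-\alpha}$ for some $\alpha>0$ (cf.\ \eqref{ass:B} and \eqref{ass:Z}). Then there is $\gamma=\gamma(N,k,\alpha)$ and, for all $R,T\ge1$, a constant $C$ independent of $u_0$ such that
\begin{equation}\label{main}
\E\Big[\ind_{t<\tau_R}\sup_{|z|\le h}\|u(t,\cdot+z)-u(t)\|_{L^1(\T)}\Big]\le C\,t^{-\gamma}\,h\log\frac1h
\end{equation}
for all $t\in(0,T]$ and $h\in(0,\frac12]$.
\end{thm}

\begin{cor}\label{cor:main}
Almost surely, $u(t)\in W^{s,p}(\T)$ for all $t\in(0,\tau_*)$, $p\in[1,\infty)$ and $0<s<\frac1p$.
\end{cor}

The range $sp<1$ is optimal, since shocks persist. The jump part of $Z$ may have arbitrarily small intensity, and the Gaussian part is arbitrary. A single stable process, constant in space, is sufficient. For the Burgers equation in dimension $N$, such a forcing raises the regularity exponent from at most $\frac1N$ to every $s<1$. To our knowledge, this is the first result in which additive noise improves on the best possible deterministic regularity of a multidimensional conservation law.

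Arguments which use only the finiteness of the kinetic measure cannot give more than $\frac13$ of a derivative for the unforced Burgers equation \cite{DW}. Our proof uses no averaging lemma and has three parts.

First, the set on which the solution oscillates by more than $\eps$ at scale $r$ has measure $O(\eps^{-K}r)$, on average in time. It is therefore no larger than a neighbourhood of a hypersurface. Here we use De Giorgi's iteration, which was brought to conservation laws by Silvestre \cite{Si}. We combine it with a quantitative form of the rigidity argument of De Lellis, Otto and Westdickenberg \cite{DOW}, in which level sets are moved along characteristics.

Second, consider a ball of radius $d$ on which the solution is close to a state $\xi$. There the equation is close to a one-dimensional Burgers equation in the direction $b'(\xi)$, and the variation in this direction is dissipated in time $d$. We derive this local Oleinik estimate from an approximate Galilean symmetry and the $L^1$ contraction, in the spirit of B\'enilan and Crandall \cite{BC}. A related cancellation for WKB data appears in \cite{CHJ}.

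Third, a jump of size $c$ replaces $b'(\xi)$ by $b'(\xi+c)$ in all balls at once, however small they are. Since $b'(\xi+c)$ contains $c^{j-1}b^{(j)}(\xi)$, jumps of $k$ well separated sizes reach the directions $b',\dots,b^{(k)}$ one after the other. Each jump then dissipates a definite part of the total variation. Small jumps are arbitrarily frequent, so the total variation decays at an arbitrarily large rate.

It is essential in the third part that the state changes in zero time. We make no claim for purely Gaussian noise, for multiplicative noise or for the second order equations of \cite{GH}. We also do not know whether the logarithm in \eqref{main} can be removed.

Section \ref{sec:prelim} contains the assumptions, the notion of solution and examples. The oscillation estimate is proved in Section \ref{sec:osc} and the main theorem in Section \ref{sec:reg}. Some facts on L\'evy processes are collected in the appendix.

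\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Let $\T=\R^N/2\pi\mathbb Z^N$. We write $\ball(x,r)$ for open balls, $Q_r(t,x)=[t-r,t+r]\times\overline\ball(x,r)$ for cylinders and $\osc$ for the essential oscillation. For $w\in L^1(\T)$ we set
\[
\omega(w,h):=\sup_{|z|\le h}\|w(\cdot+z)-w\|_{L^1},\qquad \NN(w):=1+|Dw|(\T).
\]
Fix a smooth probability density $U$ supported in $\overline\ball(0,\frac12)$ and positive in the interior, and let $U_r=r^{-N}U(\cdot/r)$. Our mollifier is $\varrho:=U_1*U_{1/2}*U_{1/4}*\cdots$. It is smooth, supported in $\overline\ball(0,1)$ and positive at $0$, and its rescalings satisfy
\begin{equation}\label{kernel}
\varrho_{2r}=U_{2r}*\varrho_r,\qquad \operatorname{supp}U_{2r}\subset\overline\ball(0,r).
\end{equation}
Constants $c,C$ may depend on $N,B,R,T$ and the law of $Z$. A parameter is called \emph{small} if it lies below such a constant. The exponents $K_1,K_2,\dots$ depend on $N,k,\alpha$ only.

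\subsection{Setting}
We assume that $B\in C^\infty(\R;\R^N)$ and that, for some $k\ge1$,
\begin{equation}\label{ass:B}
\operatorname{span}\{b'(\xi),\dots,b^{(k)}(\xi)\}=\R^N\qquad\forall\xi\in\R.
\end{equation}
For smooth fluxes this is the non-degeneracy condition of \cite{LPT} with exponent $\frac1k$, see \cite{Ju}.

Let $\U=H^q(\T)$ with $q>\frac N2+3$, and normalize its norm so that $\|z\|_{C^3}\le\|z\|$. Let $Z$ be a c\`adl\`ag $\U$-valued L\'evy process relative to a complete, right-continuous filtration $(\mathcal F_t)$, with L\'evy measure $\nu$. We assume that there are $\alpha,c_0,a_0>0$ with
\begin{equation}\label{ass:Z}
\nu(\{z\in\U:\ |z(x)|>a\})\ge c_0\,a^{-\alpha}\qquad\forall x\in\T,\ a\in(0,a_0].
\end{equation}
No moments of $Z$ are required.

\subsection{Kinetic solutions}
As usual for additive noise \cite{Kim}, we call $u$ a solution to \eqref{eq} if $v:=u-Z$ solves, path by path, the equation
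\begin{equation}\label{det}
\partial_tw+\diver B(w+Y)=0
\end{equation}
with $Y=Z$. Here $Y$ is any c\`adl\`ag path in $\U$.

\begin{defin}
A bounded function $w$, continuous in time with values in $L^1(\T)$, is a kinetic solution to \eqref{det} if there is a finite measure $m\ge0$, compactly supported in $\xi$, such that $f=\ind_{w>\xi}$ satisfies
\begin{equation}\label{kin}
\partial_tf+\diver(b(\xi+Y)f)=\partial_\xi\mu,\qquad \mu:=m+\big(b(\xi+Y)\cdot\nabla Y\big)f,
\end{equation}
in the sense of distributions.
\end{defin}

The next statement is the classical theory of \cite{Kr,LPT,Da}. The flux in \eqref{det} is smooth in $(x,w)$, and its time derivative is never needed, provided that the regularization in time is removed first in the doubling of variables.

\begin{prop}\label{prop:basic}
For $R\ge1$ there is $T_R\in(0,1]$ with the following property. If $\|w_0\|_{L^\infty}\le R$ and $\sup_t\|Y(t)\|\le R$, then on any interval of length at most $T_R$ there is a unique kinetic solution with initial value $w_0$. It is bounded by $R+1$ and depends continuously on $Y$. It is the $L^1$ limit, at each time, of the solutions to
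\begin{equation}\label{visc}
\partial_tw+\diver B(w+Y)=\kappa\Delta w
\end{equation}
with initial values $\varrho_\kappa*w_0$, as $\kappa\to0$. Moreover:
\begin{enumerate}
\item[(i)] the $L^1$ distance of two solutions is nonincreasing;
\item[(ii)] $t\mapsto e^{-Ct}\NN(w(t))$ is nonincreasing, also for \eqref{visc}, uniformly in $\kappa$;
\item[(iii)] $\omega(w(t),h)\le C(\omega(w(s),h)+h)$ for $s\le t$ and $h\le1$.
\end{enumerate}
\end{prop}

Part (iii) follows from (i) and (ii) by comparison with the solution starting from $\varrho_h*w(s)$. In particular, \eqref{eq} has a unique adapted solution on $[0,\tau_*)$.

\subsection{Applications}
The model example is the Burgers flux $B_i(\xi)=\frac{\xi^{i+1}}{i+1}$, $i=1,\dots,N$, for which $k=N$. Condition \eqref{ass:Z} holds for
\[
Z(t,x)=\sum_{l=1}^ng_l(x)L_l(t)+W(t,x),
\]
where the $g_l$ are smooth and have no common zero, the $L_l$ are $\alpha$-stable with $\alpha\in(0,2)$, $W$ is any $\U$-valued Wiener process, and all these processes are independent. This includes $Z=L(t)$, and the mean-free forcing $\cos(x_1)L_1+\sin(x_1)L_2$.

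By the maximum principle, $\frac{\dd}{\dd t}\|v\|_{L^\infty}\le\|Z\|_{C^1}\,\|b(v+Z)\|_{L^\infty}$, and $\|v\|_{L^\infty}$ is nonincreasing if $\nabla Z=0$. Hence $\tau_*=\infty$ if $Z$ is constant in space or $b$ grows at most linearly. If $Z$ has finite variation, approximation by step functions bounds $\|u(t)\|_{L^\infty}$ by $\|u_0\|_{L^\infty}$ plus the variation of $Z$ on $[0,t]$.

Two examples for the Burgers flux indicate the limits of Theorem \ref{thm:main}. If $Z=0$ and $\Psi$ is a smooth, nonconstant periodic solution of $\partial_t\Psi+\Psi^N\partial_y\Psi=0$ on a short time interval, then $u=n^{-1/N}\Psi(t,nx_N)$ is a solution whose $W^{s,1}$ norm is of order $n^{s-1/N}$. So for $N\ge2$ the estimate \eqref{main} fails without noise. It also fails for compound Poisson noise, which vanishes on $[0,t]$ with positive probability.

If $Z$ is constant in space and $u_0=\operatorname{sgn}\sin x_1$, then $u=Z(t)+\bar u(t,x_1-\int_0^tZ\,\dd s)$, where $\bar u$ solves the one-dimensional Burgers equation. This solution has a shock at all times. It therefore belongs to no $W^{s,p}$ with $sp\ge1$.

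\section{Oscillation}\label{sec:osc}

This section is deterministic. Let $w$ be a kinetic solution to \eqref{det} on an open interval $I$ of length at most $1$, with $|w|\le R$ and $\|Y\|\le R$. Let $V$ be a finite measure on $I$ such that
\begin{equation}\label{control}
\min(\|Y(t)-Y(s)\|,1)^3\le64\,V([s,t])\qquad\forall s\le t.
\end{equation}
We only consider $\xi\ge-R-1$. There $|\mu|\le m+Cf$, and testing \eqref{kin} with $\xi$ shows that $|\mu|$ has total mass at most $C$.

\begin{thm}\label{thm:osc}
Assume \eqref{ass:B}. There is $K_3$ such that, for small $\eps$ and all $r\in(0,1]$,
\[
\int_I\big|\{x\in\T:\ \osc_{\ball(x,r)}w(t)>\eps\}\big|\,\dd t\le C\eps^{-K_3}(1+V(I))\,r.
\]
\end{thm}

\subsection{Regular points}
Let $\lambda\ge1$ and $\ell\ge-R-1$. We call $(t,x)$ a \emph{$(\lambda,\ell)$-regular point} if $x$ is a Lebesgue point of $w(t)$, $[t-\frac1\lambda,t+\frac1\lambda]\subset I$, and
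\begin{equation}\label{regular}
V([t-r,t+r])\le\lambda r,\qquad|\mu|\big(Q_r(t,x)\times(\ell,\infty)\big)\le\lambda r^{N+1}\qquad\forall r\le\tfrac1\lambda.
\end{equation}
Let $F_r(t,\cdot,\xi):=\varrho_r*f(t,\cdot,\xi)$. This function takes values in $[0,1]$ and is nonincreasing in $\xi$. Set $K_1:=(k+1)(N+4)$.

\begin{lemma}\label{lem:scale}
Let $(t,x)$ be $(\lambda,\ell)$-regular, $\delta$ small, $\lambda r\le\delta^{K_1}$ and $\xi\ge\ell$. Then
\[
F_r(t,y,\xi+\delta)\le F_r(t,y',\xi)+C\delta\qquad\forall y,y'\in\overline\ball(x,r).
\]
\end{lemma}

\begin{proof}
We may assume $\xi\le R$. Let $S=\delta^{-k-1}r$, so that $S\le\min(\delta^{k+1},\frac1\lambda)$. By \eqref{control} and \eqref{regular},
\begin{equation}\label{small}
|Y-Y(t,x)|\le C\delta^{k+1}\ \text{ on }Q_S(t,x),\qquad|\mu|\big(Q_S(t,x)\times(\ell,\infty)\big)\le\delta^{2k+3}r^N.
\end{equation}

\emph{Step 1:} For $i=0,\dots,k$ let $\xi_i=\xi+\frac{k+1-i}{k+2}\delta$ and $b_i=b(\xi_i+Y(t,x))$. Given a unit vector $(\sigma,n)\in\R\times\R^N$, consider $P(\zeta)=\sigma+n\cdot b(\zeta+Y(t,x))$. By \eqref{ass:B} and compactness, $\sum_{j=0}^k|P^{(j)}(\xi)|\ge c$. A polynomial of degree $k$ is controlled by its values at $k+1$ fixed nodes, so Taylor's formula gives
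\[
\max_i|P(\xi_i)|\ge c\delta^k-C\delta^{k+1}\ge\tfrac c2\delta^k.
\]
Hence the convex hull of the vectors $\pm(1,b_i)$ contains a ball of radius $\frac c2\delta^k$ around the origin. We can therefore write
\[
(0,y'-y)=\sum_{i=0}^ks_i\,(1,b_i),\qquad\sum_{i=0}^k|s_i|\le C\delta^{-k}r.
\]
Define $X_0=(t,y)$ and $X_{i+1}=X_i+s_i(1,b_i)$, so that $X_{k+1}=(t,y')$. The $r$-neighbourhood of this polygonal path lies in $Q_S(t,x)$.

\emph{Step 2:} Let $\phi$ be a smooth probability density supported in $(-\delta^{k+1},\delta^{k+1})$ with $|\phi'|\le C\delta^{-2k-2}$. Set $G_i=\int F_r(\cdot,\cdot,\zeta)\phi(\zeta-\xi_i)\,\dd\zeta$. By monotonicity in $\zeta$,
\begin{equation}\label{order}
F_r(\cdot,\cdot,\xi+\delta)\le G_0\le G_1\le\dots\le G_k\le F_r(\cdot,\cdot,\xi).
\end{equation}
We test \eqref{kin} with $\varrho_r\,\phi(\cdot-\xi_i)$, translated along the segment from $X_i$ to $X_{i+1}$. On the support of this test function, $|b(\zeta+Y)-b_i|\le C\delta^{k+1}$. Since $0\le f\le1$, \eqref{small} yields
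\[
|G_i(X_{i+1})-G_i(X_i)|\le C|s_i|\frac{\delta^{k+1}}r+Cr^{-N}\delta^{-2k-2}\,\delta^{2k+3}r^N\le C\delta.
\]
Using this and \eqref{order} alternately, we obtain the claim.
\end{proof}

Let $c_*:=1+\sum_{j\ge1}2^{-j/K_1}$.

\begin{lemma}\label{lem:point}
Let $(t,x)$ be $(\lambda,\ell)$-regular, $\delta$ small and $\lambda h\le\delta^{K_1}$. Let $\xi_*=w(t,x)\ge\ell$. Then
\[
F_h(t,x,\xi)\ge1-C\delta\quad\text{for }\ell\le\xi\le\xi_*-c_*\delta,\qquad F_h(t,x,\xi_*+c_*\delta)\le C\delta.
\]
\end{lemma}

\begin{proof}
Let $r_j=2^{-j}h$ and $\delta_j=2^{-j/K_1}\delta$, so that $\lambda r_j\le\delta_j^{K_1}$. By \eqref{kernel} and Lemma \ref{lem:scale}, for $j\ge1$ and $\zeta\ge\ell$,
\[
F_{r_{j-1}}(t,x,\zeta)\ge F_{r_j}(t,x,\zeta+\delta_j)-C\delta_j,\qquad
F_{r_{j-1}}(t,x,\zeta+\delta_j)\le F_{r_j}(t,x,\zeta)+C\delta_j.
\]
Iterating, we find for every $j$
\[
F_h(t,x,\xi)\ge F_{r_j}(t,x,\xi_*-\delta)-C\delta,\qquad F_h(t,x,\xi_*+c_*\delta)\le F_{r_j}(t,x,\xi_*+\delta)+C\delta.
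\]
Since $x$ is a Lebesgue point, $F_{r_j}(t,x,\xi_*-\delta)\to1$ and $F_{r_j}(t,x,\xi_*+\delta)\to0$.
\end{proof}

\subsection{De Giorgi iteration}
Set $K_2:=2N(K_1+6)$.

\begin{lemma}\label{lem:DG}
Let $\eps$ be small, $r\le1$, $|\ell|\le R$, and suppose that $[t_0-2r,t_0+2r]$ is contained in $I$ and has $V$-measure at most $1$. If
\[
\int_{Q_{2r}(t_0,x_0)}(w-\ell)^+\le\eps^{K_2}r^{N+1},
\]
then $w\le\ell+\eps$ a.e.\ in $Q_r(t_0,x_0)$.
\end{lemma}

\begin{proof}
Let $Q^n$ and $\widetilde Q^n$ be the cylinders with center $(t_0,x_0)$ and radii $(1+2^{-n})r$ and $(1+\frac342^{-n})r$. Set
\[
\ell_n=\ell+(1-2^{-n})\eps,\qquad e_n=2^{-n-2}\eps,\qquad A_n=r^{-N-1}\int_{Q^n}(w-\ell_n)^+.
\]
We may assume $A_n>0$. Testing \eqref{kin} with $(\xi-\ell_n)^+$ times a cut-off between $\widetilde Q^n$ and $Q^n$ gives
\[
\sup_t\int\ind_{\widetilde Q^n}\,\big((w-\ell_n)^+\big)^2\,\dd x+|\mu|\big(\widetilde Q^n\times(\ell_n,\infty)\big)\le C2^nr^NA_n.
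\]
Let $S_n=C2^ne_n^{-2}A_n$. Then every time slice of $\{w>\ell_n+e_n\}\cap\widetilde Q^n$ has measure at most $S_nr^N$. Choose
\[
\delta=ce_n,\qquad h=(4\|\varrho\|_{L^\infty}S_n)^{1/N}r,\qquad\lambda=\delta^{K_1}/h,
\]
with $c$ so small that $c_*\delta\le e_n$ and $C\delta\le\frac12$ in Lemma \ref{lem:point}. Suppose for the moment that
\begin{equation}\label{margin}
1/\lambda\le2^{-n-2}r.
\end{equation}
Then $Q_{1/\lambda}(t,x)\subset\widetilde Q^n$ and $F_h(t,x,\ell_n+e_n)\le\frac14$ for $(t,x)\in Q^{n+1}$. Since $\ell_{n+1}=\ell_n+2e_n$, Lemma \ref{lem:point} shows that no point of $\{w>\ell_{n+1}\}\cap Q^{n+1}$ is $(\lambda,\ell_n)$-regular.

We now use the weak type maximal inequality. The second condition in \eqref{regular} fails on a subset of $Q^{n+1}$ of measure at most $C2^nr^NA_n/\lambda$. The first one fails on a set of times of measure at most $C/\lambda$, and each such time contributes a slice of measure at most $S_nr^N$. Hence
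\[
A_{n+1}\le\frac{CS_n}{\lambda r}\le M_nA_n^{1+1/N},\qquad M_n:=(C2^n/\eps)^{K_1+6}.
\]
After enlarging $C$, condition \eqref{margin} holds whenever $M_nA_n^{1/N}\le1$. If $A_n\le2^{-nN(K_1+6)}\eps^{K_2}$, then $M_nA_n^{1/N}\le(C\eps)^{K_1+6}\le2^{-N(K_1+6)}$. So this bound on $A_n$ propagates by induction, and $A_n\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:osc}]
Let $\Lambda=\max_{|\xi|\le2R}|b(\xi)|$. Choose $C_1\ge4$ such that $\varrho\ge c>0$ on $\ball(0,(2+4\Lambda)/C_1)$. Set
\[
\delta=\eps^{K_2+1},\qquad h=C_1r,\qquad\lambda=\delta^{K_1}/h,\qquad K_3=K_1(K_2+1).
\]
If $\lambda<1$ there is nothing to prove. Otherwise $r\le\delta$ and $4r\le1/\lambda$. By the maximal inequality, the points of $I\times\T$ which are not $(\lambda,-R-1)$-regular have measure at most $C(1+V(I))/\lambda$.

Let $(t_0,x)$ be regular and $\xi_*=w(t_0,x)$. Lemma \ref{lem:point} gives
\[
\int_{\ball(x,(2+4\Lambda)r)}|w(t_0)-\xi_*|\le C\delta r^N.
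\]
The entropy inequality for $|w-\xi_*|$ has a bounded source and speed at most $\Lambda$. Integrating it over a cone, we obtain
\[
\int_{\ball(x,2r)}|w(t)-\xi_*|\le C\delta r^N+Cr^{N+1}\le C\delta r^N\qquad\forall t\in[t_0,t_0+4r].
\]
Moreover, $V([t_0,t_0+4r])\le4r\lambda\le1$. We apply Lemma \ref{lem:DG} with $\eps/2$ to $w$ and to $-w$, which solves an equation of the same form. It follows that $|w-\xi_*|\le\eps/2$ on $Q_r(t_0+2r,x)$. By continuity in time, $\osc_{\ball(x,r)}w(t_0+2r)\le\eps$.

Apart from a time interval of length $2r$, the set to be estimated is therefore contained in a translate of the set of non-regular points.
\end{proof}

\section{Regularity}\label{sec:reg}

\subsection{Localization}
Fix parameters $0<h\le d_0\le\eps$, with $\eps$ small. Let $w_0\in BV(\T)$ with $|w_0|\le R$, and let $\zeta\in\U$ with $\|\zeta\|\le R$. Below, $\zeta$ is the value of the noise just before a jump. Define
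\[
d(y):=\sup\{r\le d_0:\ \osc_{\ball(y,r)}w_0\le\eps\},\qquad G:=\{y:\ d(y)\ge h\},
\]
with $\sup\emptyset=0$. The function $d$ is $1$-Lipschitz. Fix a smooth $\psi$ with $\ind_{\ball(0,1/16)}\le\psi\le\ind_{\ball(0,1/8)}$. For $y\in G$, let $\bar w(y)$ be the mean of $w_0$ on $\ball(y,h)$, let $\xi_y=\bar w(y)+\zeta(y)$, and set
\[
J_j(y):=\frac1{d(y)^N}\int\psi\Big(\frac{x-y}{d(y)}\Big)\,\dd\big|b^{(j)}(\xi_y)\cdot Dw_0\big|(x),\qquad
E(y):=1+\frac{|Dw_0|(\ball(y,d(y)/2))}{d(y)^N}.
\]
Thus $J_j$ is the local density of the variation in the direction $b^{(j)}$. Finally, let
\[
\mathcal P(w_0):=\int_{\T}\frac{\dd y}{\max(d(y),h)}.
\]
If $|x-y|<d(y)/2$, then $d(x)$ and $d(y)$ are comparable. Therefore
\begin{equation}\label{overlap}
\sup_x\int_G\frac{\ind_{|x-y|<d(y)/2}}{d(y)^N}\,\dd y\le C,\qquad\int_GE\,\dd y\le C\NN(w_0).
\end{equation}

\begin{lemma}\label{lem:loc}
We have $\omega(w_0,h)\le Ch\big(\sum_{j=1}^k\int_GJ_j\,\dd y+\mathcal P(w_0)\big)$.
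\end{lemma}

\begin{proof}
Splitting $\T$ into $\{d\ge4h\}$ and its complement, we get
\[
\omega(w_0,h)\le h|Dw_0|(\{d>2h\})+2R|\{d<4h\}|,
\]
and $|\{d<4h\}|\le4h\mathcal P(w_0)$. If $d(x)>2h$ and $|x-y|\le d(x)/32$, then $y\in G$ and $\psi(\frac{x-y}{d(y)})=1$. Hence $\int_G\psi(\frac{x-y}{d(y)})d(y)^{-N}\dd y\ge c$ for such $x$. It remains to note that $\sum_j|b^{(j)}(\xi_y)\cdot Dw_0|\ge c|Dw_0|$ by \eqref{ass:B}.
\end{proof}

\subsection{The effect of one jump}
The next lemma is deterministic. It says that a jump $z$ forces the dissipation of the variation in the direction $b^{(j)}$, once the variation in the directions $b',\dots,b^{(j-1)}$ is negligible.

\begin{lemma}\label{lem:jump}
Let $0<a\le\eta\le1$ and $\eps\le\eta$. Let $z\in\U$ with $\|z\|\le\eta$, and suppose that
\[
\|Y(s)-\zeta-z\|\le\eps\qquad\forall s\in[0,d_0].
\]
Let $w$ solve \eqref{det} on $[0,d_0]$ with $w(0)=w_0$, and set
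\[
\mathcal D:=|\NN(w_0)-\NN(w(d_0))|+d_0\,\NN(w_0).
\]
Let $\chi:\T\to[0,1]$ be measurable and vanish where $|z(y)|\le a$. Then, for $j=1,\dots,k$,
\begin{equation}\label{jump}
\int_G\chi J_j\,\dd y\le C\int_G\chi\Big[a^{1-k}\Big(\sum_{i<j}J_i+\frac1d+\eps E\Big)+\eta E\Big]\dd y+C\eta^{1-N}\mathcal D.
\end{equation}
\end{lemma}

\begin{proof}
In Steps 1 to 4, $w$ denotes the solution to \eqref{visc}, with $\kappa$ sufficiently small in terms of $h$, $\eps$ and $\NN(w_0)$. The objects $d,G,\xi_y,E$ remain those of $w_0$.

\emph{Step 1: The linearized equation.} Let $\beta=b(w+Y)$ and $\LL p=\partial_sp+\diver(\beta p)-\kappa\Delta p$. Differentiating \eqref{visc} in a direction $e\in\R^N$ gives $\LL(e\cdot\nabla w)=-\diver(\beta\,e\cdot\nabla Y)$. Hence
\begin{equation}\label{lin}
|\LL(e\cdot\nabla w)|\le C_1|e|(1+|\nabla w|).
\end{equation}
By Kato's inequality $\LL|p|\le|\LL p|$, for each unit vector $n$ the distribution
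\[
D_n:=C_1(1+|\nabla w|)-\LL|n\cdot\nabla w|
\]
is a nonnegative measure. We integrate over $[0,d_0]\times\T$ and over $n\in\mathbb S^{N-1}$. Proposition \ref{prop:basic}(ii) and the lower semicontinuity of the total variation then give
\begin{equation}\label{budget}
\limsup_{\kappa\to0}\int_{\mathbb S^{N-1}}D_n([0,d_0]\times\T)\,\dd n\le C\mathcal D.
\end{equation}
Averaging $D_n\ge0$ over $n$ also shows that $\LL|\nabla w|\le C(1+|\nabla w|)$.

\emph{Step 2: Local bounds.} Fix $y\in G$ and write $d=d(y)$, $E=E(y)$ and $\xi=\xi_y+z(y)$. Let $\Lambda\ge1$ bound $|\beta|$ and $|b(\xi)|$, uniformly in $y$, and let $s_y=d/(16\Lambda)$. We claim that, for $s\le s_y$,
\begin{equation}\label{local}
|w(s)+Y(s)-\xi|\le C\eps\ \text{ on }\ball(y,\tfrac3{16}d),\qquad\int_{\ball(y,\frac3{16}d)}|\nabla w(s)|\le Cd^NE.
\end{equation}
Let $\varphi=\varphi_0((|x-y|+\Lambda s)/d)$, where $\varphi_0$ is smooth and nonincreasing, equals $1$ on $(-\infty,\frac14]$ and vanishes on $[\frac13,\infty)$. Then $(\partial_s+\beta\cdot\nabla)\varphi\le0$ and $\kappa|\Delta\varphi|\le C\kappa h^{-2}$. Moreover, $(\partial_s+\beta\cdot\nabla-\kappa\Delta)w=-\beta\cdot\nabla Y$ is bounded. The maximum principle gives
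\[
|w-\bar w(y)|\le\eps+Cs+C(1-\varphi).
\]
Since $s\le d\le\eps$ and $|Y-\zeta(y)-z(y)|\le C\eps$ on $\ball(y,d)$, the first bound follows. For the second one, we test $\LL|\nabla w|\le C(1+|\nabla w|)$ with $\varphi$ and use Gronwall's lemma. The viscous error is at most $C\kappa h^{-2}\NN(w_0)\le h^N\le d^NE$.

\emph{Step 3: A local Oleinik estimate.} For $s\le s_y$ define
\[
\psi_y(s,x):=\psi\Big(\frac{x-y-s\,b(\xi)}d\Big),\qquad W(s,e):=\frac1{d^N}\int\psi_y(s)\,|e\cdot\nabla w(s)|\,\dd x.
\]
The function $\psi_y(s)$ is supported in $\overline\ball(y,\frac3{16}d)$. By \eqref{local}, $W(s,\cdot)$ is a seminorm bounded by $CE|\cdot|$, and
\begin{equation}\label{cutoff}
|(\partial_s+\beta\cdot\nabla+\kappa\Delta)\psi_y|\le C\eps/d.
\end{equation}
Testing the definition of $D_n$ with $\psi_y$ on $[0,s_y]$, we find
\begin{equation}\label{balance}
W(s_y,n)=W(0,n)-\Delta_y(n)+O(\eps E),\qquad\Delta_y(n):=\frac1{d^N}\int_{[0,s_y]\times\T}\psi_y\,\dd D_n\ge0.
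\end{equation}

Now take $e=b'(\xi)$ and $q=1-s\,e\cdot\nabla w$. Since $\LL1=\diver\beta$, we have
\[
\LL q=\big(b'(w+Y)-b'(\xi)\big)\cdot\nabla w+b'(w+Y)\cdot\nabla Y-s\,\LL(e\cdot\nabla w).
\]
By \eqref{lin} and \eqref{local}, $|\LL q|\le C(\eps|\nabla w|+1)$ on the support of $\psi_y$. We test $\LL|q|\le|\LL q|$ with $\psi_y$. As $q(0)=1$, \eqref{local} and \eqref{cutoff} give
\[
\frac1{d^N}\int\psi_y(s_y)|q(s_y)|\,\dd x\le C(1+\eps dE).
\]
Since $s_y|e\cdot\nabla w|\le1+|q|$ at time $s_y$, this means that
\begin{equation}\label{oleinik}
W(s_y,b'(\xi))\le C\Big(\frac1d+\eps E\Big).
\end{equation}

\emph{Step 4: Change of direction.} Let $c=z(y)$ and assume $a<|c|\le\eta$. Taylor's formula gives
\[
b'(\xi)=\sum_{i=1}^j\frac{c^{i-1}}{(i-1)!}\,b^{(i)}(\xi_y)+O(|c|^j).
\]
We solve for $b^{(j)}(\xi_y)$ and apply the seminorm $W(s_y,\cdot)$. Using \eqref{oleinik} for $b'(\xi)$ and \eqref{balance} for the terms with $i<j$, we obtain
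\begin{equation}\label{after}
W(s_y,b^{(j)}(\xi_y))\le Ca^{1-k}\Big(\sum_{i<j}W(0,b^{(i)}(\xi_y))+\frac1d+\eps E\Big)+C\eta E.
\end{equation}
To return to time $0$, let $0<|e|\le C$ and average \eqref{balance} over the unit vectors $n$ within distance $\eta$ of $e/|e|$. This cap has measure at least $\eta^{N-1}/C$, and $W(s,\cdot)$ is $CE$-Lipschitz. Hence
\begin{equation}\label{before}
W(0,e)\le W(s_y,e)+C\eta E+C\eta^{1-N}\int_{\mathbb S^{N-1}}\Delta_y(n)\,\dd n.
\end{equation}

\emph{Step 5: Conclusion.} We combine \eqref{after} with \eqref{before} for $e=b^{(j)}(\xi_y)$, multiply by $\chi(y)$ and integrate over $G$. By \eqref{overlap},
\[
\int_G\Delta_y(n)\,\dd y\le CD_n([0,d_0]\times\T).
\]
As $\kappa\to0$, we have $W(0,b^{(i)}(\xi_y))\to J_i(y)$, with the integrable bound $CE(y)$. Together with \eqref{budget}, this proves \eqref{jump}.
\end{proof}

\subsection{Summation over the jumps}
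Fix $R,T\ge1$ and let $\sigma_*=\frac12\min(T_R,T_{R+2})$. Let $t_0\le T$ and $\sigma\le\sigma_*$. Let $w_0$ be an $\mathcal F_{t_0}$-measurable $BV$ function with $|w_0|\le R$, and let $w$ solve \eqref{det} with $Y=Z$ and $w(t_0)=w_0$. Set
\[
I:=\big(t_0,(t_0+\sigma)\wedge\tau_R\big],\qquad\mathbf N:=\E\big[\ind_{t_0<\tau_R}\NN(w_0)\big].
\]
We use $w$ only on intervals of length at most $2\sigma_*$ on which $\|Z\|\le R+2$. The preceding results thus apply with $R+3$ in place of $R$.

\begin{prop}\label{prop:sum}
There is $K_4$ such that, for small $\theta$ and all $h\le\frac12$,
\[
\E\int_I\omega(w(t),h)\,\dd t\le Ch\Big(\theta\,\mathbf N+\theta^{-K_4}\log\frac1h\Big).
\]
\end{prop}

\begin{proof}
\emph{Step 1: Parameters.} Let $p=\max(1,(N+3)/\alpha)$ and define
\[
\eta_k=\theta,\qquad\eta_{j-1}=\eta_j^{pk+1},\qquad a_j=\eta_j^p,\qquad\eps=\eta_0,\qquad d_0=\eps^3.
\]
Then $\eps$ is a fixed power of $\theta$, and for $j=1,\dots,k$ we have
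\begin{equation}\label{param}
2\eps\le a_j,\qquad a_j^{1-k}\le\eta_j/\eta_{j-1}\le1/\eps.
\end{equation}
If $h>d_0$, the claim follows from $\omega\le C$. We thus assume $h\le d_0$. Let $d,G,J_j,E$ at time $t$ be built from $w(t)$ and $\zeta=Z(t-)$. They are predictable, because $w$ is adapted and continuous in $L^1$. Set
\[
\mathbf J_j:=\E\int_I\int_GJ_j\,\dd y\,\dd t,\qquad\mathbf P:=\E\int_I\mathcal P(w(t))\,\dd t.
\]

\emph{Step 2: Jumps of one size.} Fix $j$ and write $\eta=\eta_j$, $a=a_j$. By \eqref{ass:Z} and Lemma \ref{lem:noise}(i), the set $\Gamma_y=\{z:\|z\|\le\eta,\ |z(y)|>a\}$ satisfies
\[
\infty>\nu(\Gamma_y)\ge c_0\eta^{-N-3}-C\eta^{-2}\ge\eta^{-N}.
\]
Hence $\chi(y,z):=\eta^{-N}\ind_{\Gamma_y}(z)/\nu(\Gamma_y)$ takes values in $[0,1]$, and $\int\chi(y,z)\,\nu(\dd z)=\eta^{-N}$ for every $y$. Consider the events
\[
\mathcal C_t:=\Big\{\sup_{0\le s\le d_0}\|Z(t+s)-Z(t)\|\le\eps\Big\}.
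\]
By Lemma \ref{lem:noise}(i), $\p(\mathcal C_0)\ge\frac12$.

Call $t\in I$ \emph{admissible} if $z=Z(t)-Z(t-)$ satisfies $a<\|z\|\le\eta$ and $\mathcal C_t$ occurs. At each admissible time we apply Lemma \ref{lem:jump} with $Y=Z(t+\cdot)$ and the weight $\chi(\cdot,z)$.

Since $2\eps\le a$, the intervals $[t,t+d_0]$ with $t$ admissible are pairwise disjoint. In particular, there are at most $1/d_0$ of them. By Proposition \ref{prop:basic}(ii), both the supremum and the total variation of $t\mapsto\NN(w(t))$ are at most $C\NN(w_0)$. So the terms $\mathcal D$ add up to at most $C\NN(w_0)$.

We sum \eqref{jump} over the admissible times and take expectations. By Lemma \ref{lem:noise}(iii), each integral weighted by $\chi$ becomes $\p(\mathcal C_0)\eta^{-N}$ times the expected time integral of the unweighted one. Dividing by this factor and using \eqref{overlap}, we arrive at
\[
\mathbf J_j\le Ca_j^{1-k}\Big(\sum_{i<j}\mathbf J_i+\mathbf P+\eps\mathbf N\Big)+C\eta_j\mathbf N.
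\]
By \eqref{param} and induction on $j$, it follows that $\mathbf J_j\le C(\eta_j\mathbf N+\eps^{-j}\mathbf P)$. Lemma \ref{lem:loc} now gives
\begin{equation}\label{almost}
\E\int_I\omega(w(t),h)\,\dd t\le Ch\big(\theta\,\mathbf N+\eps^{-k}\mathbf P\big).
\end{equation}

\emph{Step 3: The estimate of $\mathbf P$.} We have
\[
\mathcal P(w(t))=\frac{|\T|}{d_0}+\int_h^{d_0}|\{d<r\}|\,\frac{\dd r}{r^2},
\]
and $d(y)<r\le d_0$ implies $\osc_{\ball(y,r)}w(t)>\eps$. We apply Theorem \ref{thm:osc} on the interior of $I$, with the measure $V$ of Lemma \ref{lem:noise}(ii). This yields $\mathbf P\le C\eps^{-3}+C\eps^{-K_3}\log\frac1h$. Inserting this into \eqref{almost} finishes the proof.
\end{proof}

\subsection{The proof of regularity}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M(t,h):=\E[\ind_{t<\tau_R}\,\omega(v(t),h)]$. Since $u=v+Z$, it suffices to estimate $M$.

\emph{Step 1: A first bound.} For every $\eps$ we have
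\[
\omega(v(t),h)\le C\eps+C\big|\{x:\osc_{\ball(x,2h)}v(t)>\eps\}\big|.
\]
We integrate over an interval of length $\sigma\le\sigma_*$ ending at $t$. Then we use Theorem \ref{thm:osc} with $\eps=h^{\gamma_0}$, where $\gamma_0=1/(K_3+1)$, and Proposition \ref{prop:basic}(iii). This gives
\begin{equation}\label{first}
M(t,h)\le C\sigma^{-1}h^{\gamma_0}\qquad\forall t\in[\sigma,T],\ h\le\tfrac12.
\end{equation}

\emph{Step 2: A recursive inequality.} Let $\vartheta$ be small and $t_1=t_0+\sigma\le T$ with $\sigma\le\sigma_*$. On $\{t_0<\tau_R\}$ let $w_0=\varrho_{\vartheta h}*v(t_0)$, and let $w_0=0$ otherwise. Then
\[
\|w_0-v(t_0)\|_{L^1}\le\omega(v(t_0),\vartheta h)\ \text{ on }\{t_0<\tau_R\},\qquad\mathbf N\le1+\frac{CM(t_0,\vartheta h)}{\vartheta h}.
\]
On $\{t_1<\tau_R\}$ we have $I=(t_0,t_1]$, and Proposition \ref{prop:basic}(i) and (iii) give
\[
\omega(v(t_1),h)\le2\omega(v(t_0),\vartheta h)+\frac C\sigma\int_I\omega(w(t),h)\,\dd t+Ch.
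\]
We take expectations and apply Proposition \ref{prop:sum} with $\theta=\sigma\vartheta$. With $\gamma:=K_4+1$, we obtain
\begin{equation}\label{rec}
M(t_0+\sigma,h)\le C_2\,M(t_0,\vartheta h)+C(\sigma\vartheta)^{-\gamma}\,h\log\frac1h,
\end{equation}
where $C_2$ does not depend on $\vartheta$, $\sigma$ or $h$.

\emph{Step 3: Iteration.} Fix $\vartheta$ such that $C_2\vartheta^{\gamma_0}\le\frac12$ and $C_22^\gamma\vartheta\le\frac12$. Given $t\in(0,T]$, let $\sigma=\min(t/2,\sigma_*)$ and $t_n=t-\sigma(1-2^{-n})$. Then $t_n\ge\sigma$ and $t_n-t_{n+1}=2^{-n-1}\sigma$. Applying \eqref{rec} $n$ times, we get
\[
M(t,h)\le C_2^n\,M(t_n,\vartheta^nh)+C\sigma^{-\gamma}h\sum_{i=0}^{n-1}(C_22^\gamma\vartheta)^i\log\frac1{\vartheta^ih}.
\]
By \eqref{first}, the first term is at most $C\sigma^{-1}2^{-n}$. The sum is at most $C\log\frac1h$. Letting $n\to\infty$ proves \eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
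By the estimate of $M$, almost surely,
\[
\int_0^{1/2}\omega(v(t),h)\,h^{-1-\sigma}\,\dd h<\infty
\]
for all rational $\sigma\in(0,1)$ and all rational $t\in(0,\tau_*)$. Proposition \ref{prop:basic}(iii) extends this to every $t\in(0,\tau_*)$. Since $v(t)$ is bounded, $\|v(t,\cdot+z)-v(t)\|_{L^p}^p$ is at most a multiple of $\omega(v(t),|z|)$. So the $W^{s,p}$ seminorm of $v(t)$ is finite for $sp<1$, and the same holds for $u(t)=v(t)+Z(t)$.
\end{proof}

\appendix

\section{Estimates for the noise}

We use the L\'evy--It\^o decomposition and the compensation formula in Hilbert spaces, see \cite{PZ}.

\begin{lemma}\label{lem:noise}
Let $Z$ be a L\'evy process in $\U$.
\begin{enumerate}
\item[(i)] For $a\le1$ and $r>0$, we have $\nu(\|z\|>a)\le Ca^{-2}$ and $\p(\sup_{s\le r}\|Z(s)\|>a)\le Cra^{-2}$.
\item[(ii)] There is a random measure $V$ on $[0,\infty)$ such that $\E V([0,T])<\infty$ for all $T$ and \eqref{control} holds with $Y=Z$.
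\item[(iii)] Let $\Psi(t,z)\ge0$ be predictable and vanish for $\|z\|\le a$, where $a>0$. With $\mathcal C_t$ as in the proof of Proposition \ref{prop:sum},
\[
\E\sum_{t>0}\Psi\big(t,Z(t)-Z(t-)\big)\ind_{\mathcal C_t}=\p(\mathcal C_0)\,\E\int_0^\infty\!\!\int\Psi(t,z)\,\nu(\dd z)\,\dd t.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first bound follows from $\int\min(\|z\|^2,1)\,\nu(\dd z)<\infty$. For the second one we may assume that $r/a^2$ is small. A jump of norm larger than $1$ occurs before time $r$ with probability at most $Cr$. The drift contributes at most $Cr\le a/2$. The remaining part is a martingale with second moment at most $Cr$, to which we apply Doob's inequality.

(ii) For $j\ge0$ let $T_0^j=0$ and $T_{i+1}^j=\inf\{t>T_i^j:\|Z(t)-Z(T_i^j)\|>2^{-j}\}$. Define
\[
V:=\sum_{j\ge0}8^{-j}\sum_{i\ge1}\delta_{T_i^j}.
\]
If $\|Z(t)-Z(s)\|>2^{1-j}$, then $[s,t]$ contains some $T_i^j$ with $i\ge1$, and so $V([s,t])\ge8^{-j}$. This gives \eqref{control}. For fixed $j$, the successive waiting times are independent and identically distributed. By (i), they are at least $c4^{-j}$ with probability at least $\frac12$. Hence the expected number of $T_i^j$ in $[0,T]$ is at most $C(1+4^jT)$, and $\E V([0,T])\le C(1+T)$.

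(iii) The times of the jumps of norm larger than $a$ form an increasing sequence of stopping times. By the strong Markov property at each of them, $\ind_{\mathcal C_t}$ can be replaced by $\p(\mathcal C_0)$. The compensation formula then gives the claim.
\end{proof}

\end{document}
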